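\documentclass[a4paper,leqno]{amsart}
\usepackage{amsmath,amssymb,enumerate,hyperref}

\newtheorem{theo}{Theorem}
\newtheorem{lemm}{Lemma}
\newtheorem{theoalpha}{Theorem}
\renewcommand{\thetheoalpha}{\Alph{theoalpha}}
\newtheorem{coroalpha}[theoalpha]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}{Definition}
\newtheorem{rema}{Remark}

\newcommand{\Wa}{\mathsf{Wa}_1}
\newcommand{\cL}{\mathsf{c}_{L_1}}
\newcommand{\bE}{\mathbb E}
\newcommand{\bR}{\mathbb R}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\LF}{LF}
\DeclareMathOperator{\Lip}{Lip}
\DeclareMathOperator{\Per}{Per}
\DeclareMathOperator{\std}{std}
\DeclareMathOperator{\capa}{cap}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\len}{len}

\begin{document}

\title[Trees are nearly optimal in doubling spaces]{$L_1$-distortion of Wasserstein metrics: trees are nearly optimal in doubling spaces}
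\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The $L_1$-distortion $c$ of the 1-Wasserstein metric over a finite metric space is at most the distortion of any stochastic embedding of that space into dominating trees. We prove a converse for doubling spaces: there is such an embedding with distortion $O(c\log 2c)$, where the constant depends only on the doubling constant. Hence the Lipschitz-free space over a doubling metric space embeds into $L_1$ if and only if the space embeds stochastically into trees. This settles the doubling case of a question of Baudier and Schlumprecht. We also obtain the optimal form of a theorem of Baudier, Gartland, and Schlumprecht. If a graph has isoperimetric and Lipschitz-spectral dimension $\delta>1$ with bandwidth $\beta$, then $c=\Omega(\log\beta)$. Their bound was $\Omega((\log\beta)^{1/\delta})$ and required $\delta\ge2$.
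\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Let $(X,d)$ be a finite metric space. The \emph{Lipschitz-free space} $\LF(X)$ consists of the signed measures $\sigma$ on $X$ of total mass zero, normed by
\[
\|\sigma\|_{\LF}=\sup\{\sigma(f):\Lip(f)\le1\},\qquad \sigma(f):=\int f\,d\sigma .
\]
For probability measures $\mu,\mu'$, Kantorovich duality identifies $\|\mu-\mu'\|_{\LF}$ with the least cost of transporting $\mu$ to $\mu'$. The probability measures with this metric form the \emph{1-Wasserstein space} $\Wa(X)$. We study $\cL(\Wa(X))$, the infimal distortion of a bi-Lipschitz embedding of $\Wa(X)$ into $L_1$.

The standard upper bound comes from trees. A \emph{dominating tree} is a weighted tree $T$ containing $X$ whose path metric satisfies $d_T\ge d$ on $X$. The \emph{stochastic tree distortion} $\std(X)$ is the infimum of those $C$ for which some random dominating tree satisfies $\bE\,d_T(x,y)\le Cd(x,y)$ for all $x,y\in X$. One has
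\begin{equation}\label{eq:upper}
\cL(\Wa(X))\le\std(X)=O(\log|X|).
\end{equation}
The first bound goes back to Charikar \cite{Cha} and Indyk--Thaper \cite{IT} (see \cite[Corollary 19]{BMSZ}), and the second is due to Fakcharoenphol, Rao, and Talwar \cite{FRT}.

Lower bounds have mostly been found one family at a time. Khot and Naor \cite{KN} showed that Hamming cubes attain the order $\log|X|$. Naor and Schechtman \cite{NS} obtained $\sqrt{\log|X|}$ for planar grids. Baudier, Gartland, and Schlumprecht \cite{BGS} obtained the same bound for diamond graphs, from a general theorem that we recall below. Recently, Gartland and Ostrovskii \cite{GO} reached the optimal order $\log|X|$ for planar grids and for a large class of $\oslash$-powers, including the diamond and Laakso graphs. Gartland, Ostrovskii, Rabani, and Young \cite{GORY} did so for grids of all dimensions. Further qualitative obstructions appear in \cite{GVZ} and \cite{KK}. Our main result says that, in every doubling space, the first inequality in \eqref{eq:upper} is sharp up to a logarithm. We call $X$ \emph{$K$-doubling}, where $K\ge2$, if each closed ball $B(x,2r)$ is covered by $K$ closed balls of radius $r$.

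\begin{theoalpha}\label{thm:A}
Let $X$ be a finite $K$-doubling metric space and let $c=\cL(\Wa(X))$. Then
\[
c\le\std(X)\le CK^{14}\,c\log(2c),
\]
where $C$ is an absolute constant.
\end{theoalpha}

In particular, $\std(X)$ determines $\cL(\Wa(X))$ within a factor $O_K(\log\log|X|)$. For infinite $X$, we form $\Wa(X)$ from the finitely supported measures, take $\LF(X)$ to be the corresponding completion, and let $\std(X)$ be the supremum of $\std(F)$ over finite $F\subset X$.

\begin{coroalpha}\label{cor:B}
For a doubling metric space $X$, such as any subset of $\bR^n$, the following are equivalent.
\begin{enumerate}
\item $\LF(X)$ is isomorphic to a subspace of $L_1$.
\item $\Wa(X)$ admits a bi-Lipschitz embedding into $L_1$.
\item $\std(X)<\infty$.
\end{enumerate}
\end{coroalpha}

Baudier and Schlumprecht asked whether some metric space has $\LF(X)$ isomorphic to $\ell_1$ and yet does not embed stochastically into trees (see \cite[Question 1.2]{MT} and \cite[Section 1]{AM}). By Corollary~\ref{cor:B}, no doubling space does.

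Our second theorem needs no doubling assumption and has no logarithmic loss. It concerns two notions from \cite{BGS}. Let $G$ be a finite graph, $d$ a metric on $V(G)$, and $\mu,\nu$ probability measures on $V(G),E(G)$. For $A\subset V(G)$, let $\Per(A)$ be the sum of $\nu(e)/d(e)$ over the edges with exactly one end in $A$.

\begin{defi}[Isoperimetric dimension]
The graph $G$ has \emph{isoperimetric dimension} $\delta$ with constant $C_{iso}$ if
\begin{equation}\label{eq:iso}
\min\{\mu(A),\mu(A^c)\}^{(\delta-1)/\delta}\le C_{iso}\Per(A)\qquad(\emptyset\ne A\subsetneq V(G)).
\end{equation}
\end{defi}

\begin{defi}[Lipschitz-spectral profile]
The graph $G$ has a \emph{Lipschitz-spectral profile} of dimension $\delta$ and bandwidth $\beta\ge1$, with constants $C_1,C_\infty,C_\gamma$, if there are functions $f_i$ on $V(G)$, orthogonal in $L_2(\mu)$, such that
\[
C_1^{-1}\le\|f_i\|_{L_1(\mu)}\le\|f_i\|_{L_\infty(\mu)}\le C_\infty
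\]
and, for each $s\in[1,\beta]$, at least $s^\delta/C_\gamma$ of them are $s$-Lipschitz.
\end{defi}

When both conditions hold with the same $\delta\ge2$, the lower bound of \cite[Theorem B]{BGS} has order $(\log\beta)^{1/\delta}$. The range $1<\delta<2$ is left open there.

\begin{theoalpha}\label{thm:C}
Let $\delta\in(1,\infty)$. If $G$ has isoperimetric dimension $\delta$ and a Lipschitz-spectral profile of dimension $\delta$ and bandwidth $\beta$, then
\[
\cL(\Wa(G))\ge c_0\log\beta,
\]
where $c_0>0$ depends only on $\delta,C_{iso},C_1,C_\infty,C_\gamma$.
\end{theoalpha}

\begin{rema}
Neither the order of growth nor the range of $\delta$ can be improved. By \cite[Theorem C]{BGS}, the diamond graphs $\mathsf D_{k,m}^{\oslash n}$ satisfy the hypotheses with $\delta=1+\log m/\log k$ and $\beta=k^n$, and \eqref{eq:upper} gives a matching upper bound. (For these graphs the conclusion is already in \cite{GO}.) The path $\{0,\frac1n,\dots,1\}$, with uniform $\nu$, degree measure $\mu$, and the functions $\cos(\pi jx)$, satisfies the hypotheses with $\delta=1$ and $\beta=n$. Its Wasserstein space embeds isometrically into $L_1$.
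\end{rema}

\begin{rema}
Theorem~\ref{thm:A} falls short of the statement that $\cL(\Wa(X))$ and $\std(X)$ are always comparable. We do not know whether the factor $\log(2c)$ can be removed, or whether Corollary~\ref{cor:B} holds without doubling.
\end{rema}

Both proofs start from the linearization of Naor and Schechtman. Both test the embedding on sums of measures with random signs, one sum for each dyadic value of a parameter. This use of square-root cancellation comes from \cite{GO} and \cite{GORY}, where the measures are built from the geometry of the given graphs. Here they have to be extracted from a general space.

In Section~\ref{sec:cuts} we turn an embedding into a measure on subsets of $X$. In Section~\ref{sec:dim} we prove Theorem~\ref{thm:C}, with the spectral hypothesis weakened to an upper bound on the measure of balls. The partition used there is a variant of expander decomposition (cf.~\cite{KVV}).

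The remaining sections prove Theorem~\ref{thm:A}. As in \cite{AKPW}, it suffices to find one tree that is good on average for a given weighting of the pairs. Partitioning $X$ along minimum cuts at every scale loses a logarithm even on a path. We therefore stop cutting near subsets that are bi-Lipschitz to subsets of $\bR$, in the spirit of the corona decompositions of David and Semmes \cite{DS}. Section~\ref{sec:red} states the two results needed for this. Section~\ref{sec:tree} builds the tree, and Section~\ref{sec:weight} bounds its cost in terms of the embedding. The test functions in that section are modeled on the moats used for Steiner forests in \cite{AKR,GW}.

\section{Cut measures}\label{sec:cuts}

A set \emph{separates} two points if it contains exactly one of them. For a finite metric space $X$ with at least two points, we put throughout
\[
D:=2\,\cL(\Wa(X))\ge2 .
\]
We use the following reduction: $\cL(\Wa(X))$ equals the infimal distortion of a \emph{linear} embedding of $\LF(X)$ into some $\ell_1^n$. This is \cite[Lemma 3.1]{NS}; a proof for arbitrary finite $X$ is written out in \cite{GO}.

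\begin{lemm}[Cut measure]\label{lem:cut}
There is a finite measure $m$ on the family of subsets of $X$ such that
\begin{align}
\|\sigma\|_{\LF}&\le\int|\sigma(A)|\,dm(A)&&(\sigma\in\LF(X)),\label{eq:dom}\\
m\{A:A\text{ separates }x,y\}&\le D\,d(x,y)&&(x,y\in X).\label{eq:lip}
\end{align}
\end{lemm}

\begin{proof}
The reduction gives functions $f_1,\dots,f_n$ on $X$ with $\|\sigma\|_{\LF}\le\sum_j|\sigma(f_j)|\le D\|\sigma\|_{\LF}$. Let $m$ be the sum over $j$ of the images of Lebesgue measure on $[\min f_j,\max f_j]$ under $t\mapsto\{f_j>t\}$. Since $\sigma(f_j)=\int\sigma(\{f_j>t\})\,dt$, we get \eqref{eq:dom}. The left side of \eqref{eq:lip} equals $\sum_j|f_j(x)-f_j(y)|$, which is at most $Dd(x,y)$.
\end{proof}

\section{The optimal bound in every dimension greater than one}\label{sec:dim}

Theorem~\ref{thm:C} follows from the next theorem and Lemma~\ref{lem:spec}.

\begin{theo}[Volume version]\label{thm:vol}
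Let $\delta>1$, $\beta\ge1$, and $a,b>0$. Suppose that \eqref{eq:iso} holds and that, for each $s\in[1,\beta]$, the set
\[
Y_s:=\{x:\mu(B(x,a/s))\le bs^{-\delta}\}
\]
has $\mu(Y_s)\ge a$. Then $\log\beta\lesssim\cL(\Wa(G))$.
\end{theo}

In this section, implicit constants may depend on $\delta,C_{iso},a,b$.

\begin{lemm}\label{lem:spec}
A Lipschitz-spectral profile of dimension $\delta$ and bandwidth $\beta$ implies the hypothesis on $Y_s$, with $a=\min\{(3C_1)^{-1},(2C_1^2C_\infty^2)^{-1}\}$ and $b=8C_1^2C_\infty^2C_\gamma$.
\end{lemm}

\begin{proof}
Let $f_1,\dots,f_n$ be $s$-Lipschitz members of the family, with $n\ge s^\delta/C_\gamma$, and let $F=(f_i)_{i\le n}$ take values in Euclidean $\bR^n$. We have $\int|F|^2d\mu\ge n/C_1^2$, and $|F|^2\le nC_\infty^2$ almost everywhere. So the set of $x$ with $|F(x)|^2\ge n/(2C_1^2)$ has measure at least $a$. For such $x$ and $y\in B(x,a/s)$, we have $|F(x)-F(y)|\le a\sqrt n\le|F(x)|/2$, and thus $\langle F(x),F(y)\rangle\ge|F(x)|^2/2$. By orthogonality,
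\[
\tfrac14|F(x)|^4\mu(B(x,a/s))\le\int\langle F(x),F(y)\rangle^2d\mu(y)\le C_\infty^2|F(x)|^2 .
\]
Hence $\mu(B(x,a/s))\le8C_1^2C_\infty^2/n\le bs^{-\delta}$.
\end{proof}

Given $s$, put $M=4bs^{-\delta}$ and $\psi(t)=\min\{t,M^{1/3}t^{2/3}\}$. The function $\psi$ is increasing and subadditive. For $U,A\subset V(G)$, let $t_U(A)=\min\{\mu(U\cap A),\mu(U\setminus A)\}$.

\begin{lemm}[Well-connected pieces]\label{lem:pieces}
If $M\le\frac14$, there is a family $\mathcal U$ of disjoint sets, each of measure at least $2M$ and together of measure at least $1-a/2$, such that
\[
\sum_{U\in\mathcal U}\psi(t_U(A))\lesssim\Per(A)/s\qquad(A\subset V(G)).
\]
\end{lemm}

\begin{proof}
Define $\eta$ by $2\eta C_{iso}(8b)^{1/\delta}=a/2$. Choose a partition of $V(G)$ that minimizes
\[
\tfrac12\sum_U\Per(U)-\eta s\sum_U\psi(\mu(U)),
\]
and let $\mathcal U$ consist of its parts of measure at least $2M$. Comparison with the trivial partition gives $\sum_U\Per(U)\le2\eta s$. By \eqref{eq:iso}, each part outside $\mathcal U$ has $\mu(U)\le(2M)^{1/\delta}C_{iso}\Per(U)$. These parts therefore have total measure at most $a/2$.

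Let $U\in\mathcal U$, $t=t_U(A)$, and $t'=\mu(U)-t$. Since $t'\ge\max\{t,M\}$,
\[
\psi(t+t')-\psi(t')\le\tfrac23(M/t')^{1/3}t\le\tfrac23\psi(t).
\]
Splitting $U$ along $A$ cannot lower the minimum. So the edges inside $U$ contribute at least $\eta s\psi(t)/3$ to $\Per(A)$. Now sum over $U$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:vol}]
Let $\mathcal S$ be the set of powers of two $s\in[1,\beta]$ for which $M\le\frac14$. Fix $s\in\mathcal S$. For each $U\in\mathcal U$, draw $\lfloor\mu(U)/M\rfloor$ pairs $(x_i,y_i)$, all points being independent with law $\mu(\cdot\cap U)/\mu(U)$. With independent random signs $\eps_i$, put
\[
\sigma_s=sM\sum_i\eps_i(\delta_{x_i}-\delta_{y_i}),
\]
where the sum runs over the pairs from all $U$.

We first bound the norm of $\sigma_s$ from below. Call $x_i$ \emph{isolated} if no other sample lies in $B(x_i,a/s)$. The expected number of $x_i$ in $Y_s$ is at least $a/(4M)$. Given $x_i\in Y_s$, the expected number of other samples in its ball is at most $2bs^{-\delta}/M=\frac12$. So at least $a/(8M)$ points are isolated on average. The function
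\[
\sum_{x_i\text{ isolated}}\eps_i\max\{a/(2s)-d(x_i,\cdot),0\}
\]
is 1-Lipschitz and vanishes at all other samples. Testing against it gives
\begin{equation}\label{eq:lowC}
\bE\|\sigma_s\|_{\LF}\ge a^2/16 .
\end{equation}

Next fix $A$, and write $p=\Per(A)$, $t=\sum_{U\in\mathcal U}t_U(A)$, and $q=s^{1-\delta}$. The expected number of pairs separated by $A$ is at most $2t/M$. The first and second moments give
\[
\bE|\sigma_s(A)|\le\min\{2st,\ s\sqrt{2Mt}\}.
\]
If $q\le p$, we use $\psi(t)\lesssim p/s$, which follows from Lemma~\ref{lem:pieces}. It yields
\[
s\sqrt{Mt}\lesssim\max\{q^{1/2}p^{1/2},q^{1/4}p^{3/4}\}=p\,(q/p)^{1/4}.
\]
If $q>p$, we use $t\le\min\{\mu(A),\mu(A^c)\}$ and \eqref{eq:iso} to get $st\lesssim p\,(p/q)^{1/(\delta-1)}$. Since $\delta>1$, both bounds sum geometrically over $s$, and
\[
\sum_{s\in\mathcal S}\bE|\sigma_s(A)|\lesssim\Per(A).
\]
Integrate this against $m$. By \eqref{eq:lip}, $\int\Per(A)\,dm(A)\le D$, so \eqref{eq:dom} and \eqref{eq:lowC} give $|\mathcal S|\lesssim D$. Finally, $\log\beta\lesssim|\mathcal S|+1$ and $D\ge2$.
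\end{proof}

\section{Capacities and straight sets}\label{sec:red}

From now on, $X$ is finite and $K$-doubling, $|X|\ge2$, and implicit constants are absolute. A \emph{network} $\kappa$ assigns a nonnegative weight to each unordered pair $e$ of distinct points of $X$. For a function $\rho$ on pairs, we write $\kappa(\rho)=\sum_e\kappa(e)\rho(e)$. A \emph{scale} is an integer power of $100$.

\begin{defi}[Capacity]
For $x\in X$ and a scale $r$, let $\capa(x,r)$ be the minimum, over $B(x,r)\subset U\subset B(x,5r)$, of the total $\kappa$-weight of the pairs of length at most $r$ that are separated by $U$.
\end{defi}

\begin{defi}[Straight sets and admissible measures]
A nonempty set $E\subset X$ is \emph{straight} if there is a 1-Lipschitz function $g\colon X\to\bR$ with
\[
d(u,v)\le100\,|g(u)-g(v)|\qquad(u,v\in E).
\]
A nonnegative measure $w$ on $X$ is \emph{admissible} for $\kappa$ if, for every $x\in X$ and every scale $r$, some straight set $E(x,r)\subset B(x,40r)$ has $w(E(x,r))\ge r\capa(x,r)$.
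\end{defi}

One straight set may serve many balls at many scales. On a path with unit weights, for example, a constant multiple of the counting measure is admissible. The two theorems below are proved in Sections~\ref{sec:tree} and~\ref{sec:weight}.

\begin{theo}[Trees from admissible measures]\label{thm:tree}
If $w$ is admissible for $\kappa$, then some dominating tree satisfies $\kappa(d_T)\lesssim\kappa(d)+K^8w(X)$.
\end{theo}

\begin{theo}[Admissible measures from embeddings]\label{thm:weight}
Every network $\kappa$ has an admissible measure with $w(X)\lesssim K^6D(\log D)\,\kappa(d)$.
\end{theo}

\begin{proof}[Proof of Theorem~\ref{thm:A}]
The first inequality is part of \eqref{eq:upper}. By Theorems~\ref{thm:tree} and~\ref{thm:weight}, there is $C_0\lesssim K^{14}D\log D$ such that every network has a dominating tree with $\kappa(d_T)\le C_0\kappa(d)$. Suppose that the convex hull of the dominating tree metrics misses the open convex set $\{\rho:\rho(e)<2C_0d(e)\text{ for all }e\}$. A separating functional is then a nonzero network with $\kappa(d_T)\ge2C_0\kappa(d)$ for all $T$, a contradiction. Hence $\std(X)\le2C_0$.
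\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:B}]
Clearly (1) implies (2). Subsets of a $K$-doubling space are $K^2$-doubling, so (2) implies (3) by Theorem~\ref{thm:A}. If (3) holds, the spaces $\LF(F)$, for finite $F\subset X$, embed linearly into $L_1$ with uniformly bounded distortion. They form a directed family of subspaces with dense union in $\LF(X)$. Thus $\LF(X)$ embeds into an ultrapower of $L_1$, which is an $L_1$-space. Since $\LF(X)$ is separable, (1) follows.
\end{proof}

\section{Trees from admissible measures}\label{sec:tree}

In this section we prove Theorem~\ref{thm:tree}. Fix a scale $r_0\ge\diam X$ and put $r_k=100^{-k}r_0$.

\subsection{Spines}
We construct increasing families $\mathcal S_k$ of straight sets, called \emph{spines}. Let $Z_k$ denote the union of the members of $\mathcal S_k$. The family $\mathcal S_0$ consists of one singleton. For $k\ge1$, let $W_k$ be a maximal subset of $\{x:d(x,Z_{k-1})>50r_k\}$ whose points are at mutual distances greater than $r_k$. Go through $W_k$ in order of nonincreasing $\capa(x,r_k)$. Keep a point if it is farther than $90r_k$ from all points of $W_k$ kept before it. We obtain $\mathcal S_k$ by adding to $\mathcal S_{k-1}$ the sets $E(y,r_k)$ for the kept points $y$. Then:
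\begin{enumerate}[(S1)]
\item A spine added at stage $k$ has diameter at most $80r_k$, and its distance to every other member of $\mathcal S_k$ exceeds $10r_k$.
\item Every point of $X$ is within $131r_k$ of $Z_k$.
\item $\sum_{k\ge1}\sum_{x\in W_k}r_k\capa(x,r_k)\le K^8w(X)$.
\end{enumerate}
The first two properties are immediate. For (S3), each $x\in W_k$ is within $90r_k$ of a kept point $y$ with $\capa(y,r_k)\ge\capa(x,r_k)$, and $B(y,90r_k)$ contains at most $K^8$ points of $W_k$. Moreover, $r_k\capa(y,r_k)\le w(E(y,r_k))$, and the spines are pairwise disjoint by (S1).

\subsection{Labels}
We now define maps $\ell_k\colon X\to\mathcal S_k$. Order $W_{k+1}$. For each $x\in W_{k+1}$, choose a set $U_x$ attaining $\capa(x,r_{k+1})$ and a member of $\mathcal S_k$ nearest to $x$. If $z$ lies in some $U_x$, let $\ell_k(z)$ be the spine chosen for the first such $x$. Otherwise $d(z,Z_k)\le50r_{k+1}$, and we let $\ell_k(z)$ be a member of $\mathcal S_k$ nearest to $z$. By (S2),
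\begin{equation}\label{eq:near}
d(z,\ell_k(z))\le132r_k .
\end{equation}
In particular, for all large $k$, the label $\ell_k(z)$ is the unique spine containing $z$.

Suppose that $d(u,v)\le r_{k+1}$ and that no $U_x$ separates $u$ and $v$. Then $\ell_k(u)=\ell_k(v)$. This is clear if both points lie in some $U_x$. If not, their labels are within $101r_{k+1}<10r_k$ of each other, and (S1) applies. Counting separately the pairs longer than $r_{k+1}$ and using (S3), we obtain
\begin{equation}\label{eq:labels}
\sum_{k\ge0}r_k\sum_{\{u,v\}:\,\ell_k(u)\ne\ell_k(v)}\kappa(\{u,v\})\lesssim\kappa(d)+K^8w(X).
\end{equation}

\subsection{The tree}
A \emph{node} of $z\in X$ is an initial segment $a=(S_0,\dots,S_k)$ of the sequence $(\ell_j(z))_{j\ge0}$ such that $k=0$ or $S_k\ne S_{k-1}$. Each point has finitely many nodes, and all points share the node with $k=0$. Put $S_a=S_k$ and $r_a=r_k$, and let $X_a$ be the set of points having $a$ as a node. We claim that
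\begin{equation}\label{eq:diam}
\diam X_a\lesssim r_a .
\end{equation}
We may assume $k\ge1$. By \eqref{eq:near}, every point of $X_a$ is within $132r_{k-1}$ of both $S_{k-1}$ and $S_k$. These spines are distinct. By (S1), the one added later (either one, in case of a tie) has diameter at most $8\dist(S_{k-1},S_k)\lesssim r_{k-1}$. This proves \eqref{eq:diam}.

For each node $a$, fix a point $z_a\in X_a$, a function $g_a$ witnessing that $S_a$ is straight, and a copy of the real line. Write $[z]_a$ for the point $g_a(z)$ of that line. If $a$ is not the common initial node, let $a'$ be the node immediately preceding it, and join $[z_a]_a$ to $[z_a]_{a'}$ by a segment of length $r_a$. The result is a metric tree. Place each $z\in X$ at $[z]_a$, where $a$ is its last node, and let $T$ be the finite subtree spanned by these points.

Let $a$ be a node of $z$. Let $\rho_z$ be $r_b$ if $b$ is the next node of $z$, and let $\rho_z=0$ if there is none. Then
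\begin{equation}\label{eq:two}
d_T(z,[z]_a)\lesssim\rho_z\qquad\text{and}\qquad d(z,S_a)\lesssim\rho_z .
\end{equation}
Indeed, for consecutive nodes $b',b$ of $z$, \eqref{eq:diam} gives $d_T([z]_b,[z]_{b'})\le r_b+2d(z,z_b)\lesssim r_b$, and these terms sum geometrically. The second estimate is \eqref{eq:near} at the index just before the label of $z$ changes. If it never changes, then $z\in S_a$.

Now take $u\ne v$, and define $\rho_u,\rho_v$ from their last common node $a$. The path from $u$ to $v$ contains the joining segments of their next nodes, so $d_T(u,v)\ge\rho_u+\rho_v$. Together with \eqref{eq:two}, this shows that $d_T(u,v)$ is comparable to
\[
|g_a(u)-g_a(v)|+\rho_u+\rho_v .
\]
By \eqref{eq:two} and the straightness of $S_a$, this quantity is at least a constant multiple of $d(u,v)$. Hence
\[
d(u,v)\lesssim d_T(u,v)\lesssim d(u,v)+\max\{\rho_u,\rho_v\}.
\]
If the maximum equals $r_k$, then $\ell_k(u)\ne\ell_k(v)$, because $a$ is the last common node. After multiplying $d_T$ by an absolute constant, $T$ is dominating, and \eqref{eq:labels} gives Theorem~\ref{thm:tree}.\qed

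\section{Admissible measures from embeddings}\label{sec:weight}

In this section we prove Theorem~\ref{thm:weight}. We first realize all capacities by one nested system of short paths. We then select balls, separately for each dyadic value of the capacity, and bound the sum of their radii using Lemma~\ref{lem:cut}.

\subsection{Routes}
A \emph{link} $e$ has two ends in $X$, a weight $\omega_e>0$, and a length $d(e)$ equal to the distance between its ends. Different links may have the same ends. A \emph{route} $R$ is a path of distinct links of a common weight $\omega_R$. We write $R^-$ and $R^+$ for its first and last points, and $\len(R)$ for the sum of the lengths of its links.

\begin{lemm}[Nested routes]\label{lem:routes}
There are finite families of links and of routes made from them, each route being assigned a scale, with the following properties.
\begin{enumerate}[{\rm(R1)}]
\item $\sum_e\omega_ed(e)\le36\kappa(d)$.
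\item A route of scale $r$ has $4r\le d(R^-,R^+)\le17r$ and $\len(R)\le34r$.
\item If two distinct routes share a link, then their scales differ and one is a subpath of the other.
\item The routes of scale $r$ starting in $B(x,23r)$ have total weight at least $\capa(x,r)/9$.
\end{enumerate}
\end{lemm}

\begin{proof}
An \emph{$r$-arc} is a finite path in $X$ with steps of length at most $r$, which stays within $17r$ of its first point and whose ends are at distance at least $4r$. We need two facts.

First, a path with steps at most $r$ and with ends at distance at least $4r$ is a concatenation of $r$-arcs. To see this, cut it repeatedly at the first point at distance at least $8r$ from the previous cut. If the ends of the leftover piece are less than $4r$ apart, append it to the preceding piece.

Second, by the max-flow min-cut theorem, there are finitely many weighted simple paths from $B(x,r)$ to $X\setminus B(x,5r)$, with steps at most $r$ and total weight $\capa(x,r)$, which load each pair $e$ by at most $\kappa(e)$. Stopped at their first exit from $B(x,5r)$, they are $r$-arcs contained in $B(x,6r)$.

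\emph{Step 1: a forest.} We build a rooted forest whose vertices are weighted ordered pairs of points. The \emph{length} of a vertex is the distance between its two points. The children of a vertex have the same weight as their parent and form a path between its two points. Some vertices are \emph{blocks}. A block of scale $r$ is the pair of ends of an $r$-arc, and it stores this arc for as long as it is \emph{active}. Start with the empty forest at a scale $r\ge\diam X$, where all capacities vanish. For each successively smaller scale $r$, do the following.
\begin{enumerate}[(a)]
\item Deactivate every active block, and create its children by subdividing its arc. Each step longer than $r$ becomes a leaf, called a \emph{long leaf}. Consider each maximal run of the remaining steps. If its ends are less than $4r$ apart, they form a \emph{short leaf}. Otherwise split the run into $r$-arcs, which give active blocks of scale $r$.
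\item Consider each $x\in X$ in turn. Suppose that the blocks of scale $r$ starting in $B(x,23r)$ have total weight less than $\capa(x,r)/9$. Deactivate those that are active, turning them into \emph{frozen leaves}. Then add the paths of the flow described above as new roots, which are active blocks of scale $r$.
\end{enumerate}
Once $r$ is less than the least distance in $X$, no active blocks remain and we stop. Blocks are never removed, so (R4) holds with blocks in place of routes.

At all times, the stored arcs and the long leaves together load each pair $e$ by at most $\kappa(e)$. This is clearly preserved by (a). In (b), the new arcs use only pairs of length at most $r$ inside $B(x,6r)$. No long leaf is such a pair, and every active block whose arc meets $B(x,6r)$ has just been frozen.

Let $S$ and $\Sigma$ be the total weighted lengths of the leaves and of the roots. The triangle inequality gives $\Sigma\le S$. The long leaves contribute at most $\kappa(d)$ to $S$. A short leaf created at scale $r$ is adjacent to a long leaf with the same parent, since the parent has length at least $400r$. So the short leaves contribute at most $8\kappa(d)$. An application of (b) freezes weighted length at most $17r\capa(x,r)/9$ and adds at least $4r\capa(x,r)$ to $\Sigma$. Therefore $S\le9\kappa(d)+\Sigma/2$, and so $S\le18\kappa(d)$.

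\emph{Step 2: shortcuts.} Make each leaf a link, and let this link be its route. Proceeding towards the roots, assign a route to every other vertex by concatenating the routes of its children. If the result is more than twice as long as the vertex, use instead a single new link with the same ends and weight as the vertex.

Consider the total weighted length of the routes of the highest vertices processed so far. It starts at $S$, and each new link lowers it by more than the weighted length of that link. So the new links have total weighted length at most $S$, which gives (R1). We retain the routes of the blocks, with their scales. Properties (R2) and (R4) are clear. Incomparable vertices have routes without common links, and blocks of the same scale are incomparable. The route of a descendant is either a subpath of the route of its ancestor or has no link in common with it. This gives (R3).
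\end{proof}

\subsection{Selection of balls}
Let $h(x,r)$ be the total weight of the routes of scale $r$ starting in $B(x,r)$. We regard $X$ as a subset of the normed space $\mathcal Y=\ell_\infty(X)$.

Fix $\lambda\in\{2^n:n\in\mathbb Z\}$. We go through the finitely many pairs $(x,r)$ with $\lambda\le h(x,r)<2\lambda$, in order of nondecreasing $r$, and select some of them. For a selected pair $i=(x_i,r_i)$, let $B_i$ be the closed ball in $\mathcal Y$ with center $x_i$ and radius $5r_i$. A selected pair is \emph{current} until it is \emph{retired}.

When we reach $(x,r)$, let $J$ be the set of current $j$ with $d(x,x_j)\le4r$. Let $Q_0$ be the closed ball in $\mathcal Y$ with center $x$ and radius $r$. For $z\in\mathcal Y$, put
\[
\phi(z)=\min\big\{\dist(Q_0,Q_1)+\dots+\dist(Q_{n-1},Q_n)+\dist(Q_n,z)\big\},
\]
where $n\ge0$ and $Q_1,\dots,Q_n$ are distinct balls $B_j$ with $j\in J$. The function $\phi$ is 1-Lipschitz, vanishes on $Q_0$, and is constant on each $B_j$ with $j\in J$. Apply the first of the following rules that fits.
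\begin{enumerate}
\item If some selected $j$ has $r_j=r$ and $d(x,x_j)\le10r$, do nothing.
\item If $\sum_{j\in J}r_j\ge2r$, select $(x,r)$, call it \emph{crowded}, and retire $J$.
\item If $\phi(z)\ge r$ whenever $\|z-x\|\ge3r$, select $i=(x,r)$, call it \emph{free}, retire $J$, and put $g_i=\min\{\phi,r\}$.
\item Otherwise do nothing.
\end{enumerate}
Define
\[
w_\lambda=\sum_{i\text{ selected}}r_i\delta_{x_i},\qquad L_\lambda=\sum_{i\text{ free}}r_i .
\]

\begin{lemm}[Properties of the selection]\label{lem:select}\
\begin{enumerate}[{\rm(i)}]
\item $w_\lambda(X)\le2L_\lambda$.
\item $\sum_{i\text{ free}}|g_i(u)-g_i(v)|\le d(u,v)$ for all $u,v\in X$.
\item If $\lambda\le h(x,r)<2\lambda$, then some straight set $E\subset B(x,10r)$ has $w_\lambda(E)\ge r/12000$.
\end{enumerate}
\end{lemm}

\begin{proof}
(i) Each pair is retired at most once. So the radii of the crowded pairs sum to at most $w_\lambda(X)/2$.

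(ii) When rule (1) does not apply, all $j\in J$ have $r_j\le r/100$. Hence $B_j\subset B_i$ whenever $i$ retires $j$, and at any time every selected ball lies in a current one. Suppose that $i=(x,r)$ is selected as free. A current ball $B_j$ with $j\notin J$ has either $r_j\le r/100$ and $d(x,x_j)>4r$, or $r_j=r$ and $d(x,x_j)>10r$. In both cases it lies in $\{z:\|z-x\|\ge3r\}$, where $g_i=r$. Thus $g_i$ is constant on each previously selected ball, and it is also constant outside $B_i$. Consequently, at almost every point of the segment from $u$ to $v$, at most one $g_i$ has nonzero derivative along the segment. Integration gives (ii).

(iii) Under rules (1)--(3), the center of a selected pair of scale $r$ is a suitable singleton. Suppose that rule (4) applies. Then there are a point $z$ with $\|z-x\|\ge3r$ and balls $Q_1,\dots,Q_n$ for which the sum defining $\phi(z)$ is less than $r$. Let $Q_l$ have center $z_l$ and radius $5\rho_l$. Since rule (2) fails, $\sum_l\rho_l<2r$.

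Let $\gamma\colon[0,\Lambda]\to\mathcal Y$ parametrize by arc length the polygon that starts at a point of $Q_0$ nearest to $z_1$, visits $z_1,\dots,z_n$ at times $t_1,\dots,t_n$, and ends at $z$. Then $\Lambda\le21r$, and the intervals $I_l=[t_l-5\rho_l,t_l+5\rho_l]$ cover $[0,\Lambda]$ except for a set of measure less than $r$. As in the rising sun lemma, consider
\[
f(t)=\|\gamma(t)-x\|-t/42,\qquad\Theta=\{t:f(t)=\max\nolimits_{[0,t]}f\}.
\]
We have $f(\Lambda)-f(0)\ge3r/2$, and $f(\Theta)$ contains $[f(0),f(\Lambda)]$. For $s<t$ in $\Theta$, we have $0\le f(t)-f(s)\le t-s$. Hence $\Theta$ has measure at least $3r/2$, and
\begin{equation}\label{eq:sun}
\big|\|\gamma(t)-x\|-\|\gamma(s)-x\|\big|\ge|t-s|/42\qquad(s,t\in\Theta).
\end{equation}
The intervals $I_l$ that meet $\Theta$ therefore cover a set of measure at least $r/2$. Apply the finite Vitali covering lemma to their enlargements $[t_l-1000\rho_l,t_l+1000\rho_l]$. We obtain a set $H$ of indices whose enlargements are disjoint and for which $6000\sum_{l\in H}\rho_l\ge r/2$. For distinct $l,l'\in H$, apply \eqref{eq:sun} to points of $I_l\cap\Theta$ and $I_{l'}\cap\Theta$. This gives
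\[
|d(x,z_l)-d(x,z_{l'})|\ge\frac{|t_l-t_{l'}|}{42}-6(\rho_l+\rho_{l'})\ge\frac{|t_l-t_{l'}|}{100}\ge\frac{d(z_l,z_{l'})}{100}.
\]
So $E=\{z_l:l\in H\}\subset B(x,4r)$ is straight, and $w_\lambda(E)\ge r/12000$.
\end{proof}

\subsection{The contribution of a cut}
For $A\subset X$, let $P(A)$ be the total weight of the links whose ends are separated by $A$. By \eqref{eq:lip} and (R1),
\begin{equation}\label{eq:budget}
\int P(A)\,dm(A)\le36D\kappa(d).
\end{equation}
Put
\[
\theta=\frac1{1500D},\qquad N=K^{\lceil\log_2(36/\theta)\rceil},\qquad\tau=\frac{\theta}{2N^2}.
\]
Every ball of radius $18r$ in $X$ can be partitioned into at most $N$ sets of diameter at most $\theta r$. Also, $\log(1/\tau)\lesssim\log K\log D$.

\begin{lemm}\label{lem:level}
For every dyadic $\lambda$,
\[
\lambda L_\lambda\le68\int_{\{P(A)>\tau\lambda\}}\min\big\{P(A),\sqrt{2\lambda P(A)}\big\}\,dm(A).
\]
\end{lemm}

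\begin{proof}
The index $i$ runs over the free pairs. Let $\mathcal R_i$ be the set of routes counted by $h(x_i,r_i)$. These sets are disjoint, by rule (1). By (R2), a route $R\in\mathcal R_i$ ends at distance between $3r_i$ and $18r_i$ from $x_i$. In particular,
\begin{equation}\label{eq:cross}
g_i(R^+)-g_i(R^-)=r_i .
\end{equation}

\emph{Step 1: maximal routes.} Let $\mathcal M_i\subset\mathcal R_i$ consist of the routes that are maximal under inclusion in $\bigcup_j\mathcal R_j$. By (R3), distinct maximal routes have no common link. Fix a maximal route $R$. For each $j$, the members of $\mathcal R_j$ contained in $R$ have no common links either, since they have the same scale. So \eqref{eq:cross} and Lemma~\ref{lem:select}(ii), applied to the links of $R$, give
\[
\sum_jr_j\,|\{R'\in\mathcal R_j:R'\subset R\}|\le\len(R).
\]
All these subroutes have weight $\omega_R$. Multiplying by $\omega_R$, summing over $R$, and using (R2), we get
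\begin{equation}\label{eq:max}
\lambda L_\lambda\le\sum_ir_i\sum_{R\in\mathcal R_i}\omega_R\le34\sum_ir_i\sum_{R\in\mathcal M_i}\omega_R .
\end{equation}

\emph{Step 2: random signs.} Put $\sigma_i=\sum_{R\in\mathcal M_i}\omega_R(\delta_{R^+}-\delta_{R^-})$. Let $p_i(A)$ be the total weight of the routes in $\mathcal M_i$ whose ends are separated by $A$. Then
\begin{equation}\label{eq:pi}
|\sigma_i(A)|\le p_i(A)\le2\lambda\qquad\text{and}\qquad\sum_ip_i(A)\le P(A).
\end{equation}
The last inequality holds because each such route contains a link whose ends are separated by $A$, and these links are distinct. For any signs $\eps_i$, the function $\sum_i\eps_ig_i$ is 1-Lipschitz on $X$, by Lemma~\ref{lem:select}(ii). We test $\sum_i\eps_i\sigma_i$ against it and average over independent signs. By \eqref{eq:cross}, \eqref{eq:max}, and \eqref{eq:dom},
\begin{equation}\label{eq:signs}
\frac{\lambda L_\lambda}{34}\le\sum_i\sigma_i(g_i)\le\bE\Big\|\sum_i\eps_i\sigma_i\Big\|_{\LF}\le\int\Big(\sum_ip_i(A)^2\Big)^{1/2}dm(A).
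\end{equation}

\emph{Step 3: cuts of small weight.} We claim that, for every $i$,
\begin{equation}\label{eq:light}
\int_{\{P(A)\le\tau\lambda\}}p_i(A)\,dm(A)\le21D\theta\lambda r_i\le\frac{\lambda r_i}{68}.
\end{equation}
Partition $B(x_i,18r_i)$ into at most $N$ sets of diameter at most $\theta r_i$. Sort the routes of $\mathcal M_i$ into at most $N^2$ groups, according to the sets containing their first and last points. The groups of weight less than $\theta\lambda/N^2$ have total weight at most $\theta\lambda$. By \eqref{eq:lip} and (R2), they contribute at most $17D\theta\lambda r_i$.

Consider any other group. Draw two independent routes $R,\tilde R$ from it, with probabilities proportional to the weights. Let $q(A)$ be the probability that $A$ separates the ends of $R$. If $P(A)\le\tau\lambda$, then $q(A)\le\frac12$ by \eqref{eq:pi}, and so $q(A)\le2q(A)(1-q(A))$. The right side is the probability that $A$ separates the ends of exactly one of $R,\tilde R$. In that event, $A$ separates $R^-$ from $\tilde R^-$ or $R^+$ from $\tilde R^+$. Both of these pairs have length at most $\theta r_i$, so \eqref{eq:lip} gives
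\[
\int_{\{P(A)\le\tau\lambda\}}q(A)\,dm(A)\le2D\theta r_i .
\]
The groups have total weight at most $2\lambda$, and \eqref{eq:light} follows.

By \eqref{eq:light}, the sets with $P(A)\le\tau\lambda$ contribute at most $\lambda L_\lambda/68$ to the last integral in \eqref{eq:signs}. On the other sets, \eqref{eq:pi} bounds the integrand by $\min\{P(A),\sqrt{2\lambda P(A)}\}$. This proves the lemma.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:weight}]
For $P>0$, the sum of $\min\{P,\sqrt{2\lambda P}\}$ over dyadic $\lambda\le P$ is $O(P)$. There are $O(\log(1/\tau))$ dyadic values with $P<\lambda<P/\tau$, and each contributes at most $P$. Put $w_*=\sum_\lambda\lambda w_\lambda$. By Lemma~\ref{lem:select}(i), Lemma~\ref{lem:level}, and \eqref{eq:budget},
\[
w_*(X)\le2\sum_\lambda\lambda L_\lambda\lesssim\log(1/\tau)\int P(A)\,dm(A)\lesssim(\log K)\,D(\log D)\,\kappa(d).
\]

Suppose that $\capa(x,r)>0$. The ball $B(x,23r)$ is covered by $K^5$ balls of radius $r$. By (R4), there is $x'\in B(x,24r)$ with $h(x',r)\ge\capa(x,r)/(9K^5)$. Lemma~\ref{lem:select}(iii) then gives a straight set $E\subset B(x',10r)\subset B(x,40r)$ with
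\[
w_*(E)\ge\frac{r\,h(x',r)}{24000}\ge\frac{r\capa(x,r)}{216000\,K^5}.
\]
If $\capa(x,r)=0$, we take $E=\{x\}$. Thus $w=216000\,K^5w_*$ is admissible and satisfies the required bound.
\end{proof}

\end{document}
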